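\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\def\Q{\mathbb{Q}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cO{{\mathcal O}}
\def\Bp{{\mathbf B}_+}
\def\hpi{\widehat{\pi}_1}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\begin{document}
\title{Uniform bounds for pluricanonical base loci on varieties with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A smooth complex projective variety $X$ with many finite \'etale covers has many pluricanonical forms. To make this precise, denote by $\hpi$ the algebraic fundamental group and by $V^\nu$ the normalization of a variety $V$. Let $\Sigma(X)$ be the union of all positive-dimensional irreducible subvarieties $V\subset X$ such that $\hpi(V^\nu)\to\hpi(X)$ has finite image. One says that $\hpi(X)$ is {\em large} if $\Sigma(X)$ is empty, and {\em generically large} if $\Sigma(X)$ misses a very general point. It is large, for instance, when the Albanese map is finite and when $X$ is a compact quotient of a bounded symmetric domain by a torsion-free lattice.

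For $X$ of general type and dimension $n$, with $\hpi(X)$ generically large, Koll\'ar showed in \cite[Chapter 16]{K2} that:
\begin{itemize}
\item $|mK_X|$ is nonempty for $m\geq 2$ and has positive dimension for $m\geq 4$;
\item $|mK_X|$ defines a birational map for $m\geq 10^n$.
\end{itemize}
The first statement is uniform: it does not involve $n$. This raises the problem of controlling the geometry of $|mK_X|$, and first of all its base locus, with equally uniform bounds.

Much is known when the covers come from an abelian variety, thanks to Chen and Hacon \cite{CH}, Pareschi and Popa \cite{PP}, and Jiang, Lahoz and Tirabassi \cite{JLT}. If the Albanese map is finite, $|2(K_X+L)|$ is base-point-free for every ample $L$. If it is generically finite and $X$ is of general type, $|3K_X|$ is birational. The proofs move sections along $\operatorname{Pic}^0(X)$, which is not possible for a general fundamental group.

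When $K_X$ is ample, one can use instead the results on Fujita's conjecture. The quadratic bound of Angehrn and Siu \cite{AS} was recently made linear by Han \cite{H}, and the preprint \cite{O} gives freeness of $|mK_X|$ for $m\geq n+2$. All these bounds grow with $n$. To my knowledge, it was not known whether a fixed multiple of $K_X$ suffices even to remove the fixed components. We prove that a uniform bound exists in every given codimension (Theorems \ref{fixed} and \ref{main}).

\medskip\noindent{\bf Theorem } {\em Let $X$ be a smooth complex projective variety of general type. Let $W$ be an irreducible component of the base locus of $|mK_X|$ which is not contained in $\Sigma(X)$.
\begin{itemize}
\item If $m\geq 4$, then $\codim W\geq 2$.
\item If $m\geq 2^{c+2}$ for some integer $c\geq1$, then $\codim W>c$.
\end{itemize}
In particular, if $\hpi(X)$ is large, $|mK_X|$ has no fixed component for any $m\geq 4$, whatever the dimension of $X$.}\medskip

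The exceptional divisor of a blow-up shows that components contained in $\Sigma(X)$ have to be set aside. The same arguments apply to adjoint bundles.

\medskip\noindent{\bf Theorem } {\em Let $X$ be a smooth complex projective variety with $\hpi(X)$ large, and let $L$, $L_1$, $L_2$ be ample line bundles on $X$. Then
$$|(K_X+L_1)+(K_X+L_2)|$$
has no fixed component. For $m\geq 2^{c+2}$, the base locus of $|m(K_X+L)|$ has codimension greater than $c$.}\medskip

The first assertion is optimal, since a single adjoint system may be a theta divisor. We also bound the singularities of a general pluricanonical divisor, in all codimensions at once (Corollary \ref{lct}).

These results solve only part of the uniformity problem. I do not prove that a single value of $m$ gives freeness, or birationality, in all dimensions. I also do not know whether the bounds $4$ and $2^{c+2}$ can be lowered.

\section{Preliminaries}

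We work over the complex numbers. Subvarieties are closed and irreducible, $\equiv$ stands for numerical equivalence, and $\cI_Z$ is the ideal sheaf of $Z$. In this section $X$ is a smooth projective variety.

\medskip\noindent{\bf Multiplier ideals.} Let $D$ be an effective $\Q$-divisor on $X$ and let $\cJ(D)$ be its multiplier ideal. The following properties can be found in \cite[Chapter 9]{L}.
\begin{itemize}
\item (Nadel vanishing) If $N$ is a line bundle and $N-K_X-D$ is ample, $N\otimes\cJ(D)$ has no higher cohomology.
\item If $p$ is \'etale, $\cJ(p^*D)=p^*\cJ(D)$.
\item (Bertini) Let $G$ be a general member of a linear system. Then $\cJ(sD+tG)=\cJ(sD)$ outside the base locus of the system, for all $s\geq0$ and $0\leq t<1$.
\item On an open set where $(X,D)$ is log canonical (lc), $\cJ(D)$ is a radical ideal and $(X,sD)$ is klt for $0\leq s<1$.
\end{itemize}

\medskip\noindent{\bf Log canonical centers.} A subvariety $Z\subsetneq X$ is an {\em lc center} of $D$ if $(X,D)$ is lc at the generic point of $Z$ and $Z$ is the image of a divisor of log discrepancy $0$. Nothing is required of the pair at other points.

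Suppose that $(X,D)$ is lc at the generic point of a subvariety $W$. Then $\mult_WD\leq\codim W$. Moreover, if some lc center contains $W$, there is a smallest one containing $W$ (\cite[Proposition 1.5]{Ka}).

\medskip\noindent{\bf Augmented base loci.} Let $L$ be a $\Q$-divisor. A subvariety $Z$ is not contained in the augmented base locus $\Bp(L)$ exactly when $L\equiv A+E$, with $A$ ample and $E$ an effective $\Q$-divisor whose support does not contain $Z$.

If $X$ is of general type, every component of $\Bp(K_X)$ is uniruled (\cite{BBP}). Since rational curves lie in $\Sigma(X)$, we then have
\begin{equation}\label{bplus}
\Bp(K_X)\subset\Sigma(X).
\end{equation}

\medskip\noindent{\bf \'Etale covers.} Let $p:Y\to X$ be finite \'etale. By Riemann--Roch, $\chi(Y,p^*\mathcal F)=\deg(p)\,\chi(X,\mathcal F)$ for every coherent sheaf $\mathcal F$. The next lemma is due to Koll\'ar (\cite{K2}, see also \cite[5.11]{K3}). We include the argument because we need it at a prescribed point.

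\begin{lemm}\label{cover}
Let $H$ be an ample line bundle on $X$, let $x\in X\setminus\Sigma(X)$, and let $q>0$. There exist a connected finite \'etale cover $p:Y\to X$ and a closed subset $T\subset Y$ disjoint from $p^{-1}(x)$ such that
$$(p^*H)^{\dim V}\cdot V>q$$
for every positive-dimensional subvariety $V\subset Y$ not contained in $T$.
\end{lemm}

\begin{proof}
The positive-dimensional subvarieties of $X$ through $x$ of $H$-degree at most $q$ form a bounded family. After stratifying the parameter space, their normalizations form finitely many topologically locally trivial families. The images of their fundamental groups in $\hpi(X)$ therefore fall into finitely many conjugacy classes. These images are infinite, so there is a finite quotient $\Gamma$ of $\hpi(X)$ in which each has order greater than $q$. Let $p$ be the corresponding Galois cover.

Let $V\subset Y$ be a positive-dimensional subvariety meeting $p^{-1}(x)$. Either $p(V)$ has degree greater than $q$, or it belongs to the family above. In the second case the degree of $V\to p(V)$, which is the order of the image of $\hpi(p(V)^\nu)$ in $\Gamma$, exceeds $q$. In both cases $V$ has degree greater than $q$.

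We take for $T$ the union of all positive-dimensional subvarieties of $Y$ of degree at most $q$. It is closed because Chow varieties are proper.
\end{proof}

\section{When is a log canonical center outside the base locus?}

We show in this section that an adjoint bundle has sections which do not vanish on a given lc center. We first express vanishing on the center as the difference between two multiplier ideals. This difference is measured by an Euler characteristic, so it can be detected on an \'etale cover.

\begin{defi}
Let $\Delta$ be an effective $\Q$-divisor on $X$. A subvariety $Z\subsetneq X$ is an {\em isolated center} of $\Delta$ if there is an open set $U$ meeting $Z$ on which $(X,\Delta)$ is lc and $\cJ(\Delta)=\cI_Z$. By convention, $X$ itself is an isolated center of every $\Delta$.
\end{defi}

\begin{lemm}\label{perturb}
Let $N$ be a line bundle and let $D$ be an effective $\Q$-divisor on $X$. Let $Z$ be either $X$ or an lc center of $D$, and assume $Z\not\subset\Bp(N-K_X-D)$. There exist an effective $\Q$-divisor $\Delta$ and a rational number $\theta\in(0,1)$ such that:
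\begin{itemize}
\item[1)] $N-K_X-\tau\Delta$ is ample for all $\tau\in[\theta,1]$;
\item[2)] $Z$ is an isolated center of $\Delta$;
\item[3)] if $Z\neq X$, we have $\cJ(\Delta)=\cJ(\theta\Delta)\cap\cI_Z$ on all of $X$.
\end{itemize}
\end{lemm}

\begin{proof}
Adding to $D$ an effective $\Q$-divisor which does not contain $Z$, we may assume that $N-K_X-D$ is ample. If $Z=X$, we take $\Delta=D$ and $\theta$ close to $1$. Assume from now on that $Z\neq X$.

Let $C$ be a general member of a linear system whose base locus is $Z$. For a small rational $\eta>0$, let $\delta$ be the lc threshold of $C$ with respect to $(X,(1-\eta)D)$ at the generic point of $Z$. If $E$ is a divisor of log discrepancy $0$ for $D$ with image $Z$, then
$$0<\delta\leq\eta\,\frac{\ord_ED}{\ord_EC}.$$
Set $D'=(1-\eta)D+\delta C$. For $\eta$ small, $\delta<1$ and $N-K_X-D'$ is ample. By Bertini, $(X,D')$ is klt at every point outside $Z$ where $(X,D)$ is lc. Hence $Z$ is an isolated center of $D'$. Let $U$ be an open set as in the definition.

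Choose an effective divisor $R$ whose support contains $X\setminus U$ but not $Z$. On a log resolution $\mu$ of $D'+R$, write
$$\mu^*D'=\sum a_iF_i,\qquad \mu^*R=\sum b_iF_i.$$
Set $\Delta=D'+\varepsilon R$, where $\varepsilon>0$ is a small rational number such that $N-K_X-\Delta$ is ample and $a_i+\varepsilon b_i$ is not an integer when $b_i>0$. For $\theta$ close to $1$, items 1) and 2) hold, and
\begin{equation}\label{floor}
\lfloor\theta(a_i+\varepsilon b_i)\rfloor=\lfloor a_i+\varepsilon b_i\rfloor\qquad\text{whenever } b_i>0.
\end{equation}

The inclusion $\cJ(\Delta)\subset\cJ(\theta\Delta)\cap\cI_Z$ is clear. Conversely, let $f$ be a local section of $\cJ(\theta\Delta)\cap\cI_Z$. We check the vanishing condition that $\cJ(\Delta)$ imposes along each $F_i$. If $b_i>0$, it holds by (\ref{floor}). If $b_i=0$, the generic point of $\mu(F_i)$ lies outside $R$. There we have $\cJ(\Delta)=\cI_Z$, so the condition holds again. This proves 3).
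\end{proof}

The following lemma is the cutting step of Angehrn and Siu \cite{AS} (see also \cite[\S10.4]{L}). We only need it at a general point of the center, where the proof is short.

\begin{lemm}\label{cut}
Let $Y$ be a smooth projective variety and let $Z$ be an isolated center, of dimension $d>0$, of an effective $\Q$-divisor $\Delta$ on $Y$. Let $U_0$ be an open set meeting $Z$ and let $A$ be an ample $\Q$-divisor with $A^d\cdot Z>d^d$. There is an effective $\Q$-divisor $G\equiv A$ such that, for every small rational $\eta>0$, some divisor
$$(1-\eta)\Delta+tG,\qquad t\in(0,1)\cap\Q,$$
has an isolated center $Z'\subsetneq Z$ which meets $U_0$.
\end{lemm}

\begin{proof}
Let $z\in Z\cap U_0$ be a general point. For $k$ large and divisible, $kA|_Z$ has a nonzero section vanishing to order greater than $kd$ at $z$. We may also assume that this section lifts to $Y$ and that $\cI_Z(kA)$ is globally generated. Let $kG$ be the divisor of a general lift. It does not contain $Z$, and $\cJ(\Delta+G)=\cJ(\Delta)$ outside $Z$ by Bertini.

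We claim that $(Y,\Delta+G)$ is not lc at $z$. This is clear if $Z=Y$. Otherwise, on a log resolution of $\Delta$ fixed before the choice of $z$, let $E$ be a divisor of log discrepancy $0$ with image $Z$. Let $F$ be a component of the fiber of $E\to Z$ over $z$. Since $z$ is general, $F$ is smooth of codimension $d$ in $E$, and $E$ is the only component of the normal crossing divisor that contains $F$.

At the generic point of $F$, choose regular parameters $y,u_1,\dots,u_d$, where $y$ defines $E$. Let $v$ be the monomial valuation with $v(y)=kd+1$ and $v(u_i)=1$. Its center on $Y$ is $z$ and its log discrepancy for $\Delta$ is $d$. The restriction to $E$ of a local equation of $kG$ vanishes to order greater than $kd$ along $F$. Thus $v(G)>d$, and the claim follows.

For $\eta$ small, $(Y,(1-\eta)\Delta+G)$ is still not lc at $z$, while $(Y,(1-\eta)\Delta)$ is klt at $z$. Let $t\in(0,1)$ be the lc threshold of $G$ at $z$ for the latter pair. Near $z$, the non-klt locus of $(1-\eta)\Delta+tG$ is a proper closed subset of $Z$. We take for $Z'$ one of its components through $z$.
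\end{proof}

\begin{theo}\label{center}
Let $X$ be a smooth projective variety, $N$ a line bundle, and $D$ an effective $\Q$-divisor. Let $Z$ be either $X$ or an lc center of $D$. If $Z$ is contained neither in $\Sigma(X)$ nor in $\Bp(N-K_X-D)$, then
$$Z\not\subset\Bs|N|.$$
\end{theo}

\begin{proof}
Take $\Delta$ and $\theta$ as in Lemma \ref{perturb} and set
$$\cJ_1=\cJ(\theta\Delta),\qquad \cJ_2=\cJ_1\cap\cI_Z.$$
The ideal $\cJ_2$ is $\cJ(\Delta)$ if $Z\neq X$, and is zero if $Z=X$. By Nadel vanishing, the sheaves $N\otimes\cJ_i$ and their pull-backs by any finite \'etale cover $p:Y\to X$ have no higher cohomology. Therefore
\begin{equation}\label{mult}
h^0\big(Y,p^*(N\otimes\cJ_i)\big)=\deg(p)\,h^0(X,N\otimes\cJ_i),\qquad i=1,2.
\end{equation}
We want $h^0(X,N\otimes\cJ_1)>h^0(X,N\otimes\cJ_2)$. By (\ref{mult}), it is enough to prove this inequality on one cover.

Let $n=\dim X$. Fix an ample line bundle $H$ and a rational number $\alpha>0$ such that $N-K_X-\tau\Delta-n\alpha H$ is ample for all $\tau\in[\theta,1]$. Apply Lemma \ref{cover} to a point of $Z\setminus\Sigma(X)$, with $q=\max_{1\leq d\leq n}(d/\alpha)^d$. We obtain $p:Y\to X$ and $T\subset Y$.

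Let $\widetilde Z$ be an irreducible component of $p^{-1}(Z)$. It is an isolated center of $p^*\Delta$. It maps onto $Z$, so it is not contained in $T$. Hence it meets the open set $U_0$ of points of $Y\setminus T$ where $p^*\cJ_1$ is trivial.

Every subvariety $V$ of dimension $d>0$ which meets $U_0$ satisfies $(\alpha p^*H)^d\cdot V>d^d$. Starting from $p^*\Delta$ and $\widetilde Z$, we can therefore apply Lemma \ref{cut} with $A=\alpha p^*H$ until the center is a point. This takes at most $n$ steps. Choosing $\eta$ small each time, we get a divisor
$$\Delta'=\tau p^*\Delta+G',\qquad \theta<\tau\leq1,$$
with $G'$ effective, $G'\equiv\beta p^*H$ and $0\leq\beta\leq n\alpha$, which has a point $z\in\widetilde Z\cap U_0$ as an isolated center.

The divisor $p^*N-K_Y-\Delta'$ is ample, so $H^1(Y,p^*N\otimes\cJ(\Delta'))=0$. The subscheme defined by $\cJ(\Delta')$ has the reduced point $z$ as a connected component. Hence there is a section $\sigma$ of $p^*N$ with $\sigma(z)\neq0$ which belongs to $\cJ(\Delta')$ on $Y\setminus\{z\}$.

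Now $\cJ(\Delta')\subset p^*\cJ_1$ and $p^*\cJ_1$ is trivial at $z$, so $\sigma$ is a section of $p^*(N\otimes\cJ_1)$. It is not a section of $p^*(N\otimes\cJ_2)$, because it does not vanish on $\widetilde Z$.
\end{proof}

\begin{rema}
The case $Z=X$ is Koll\'ar's nonvanishing theorem (\cite[Chapter 16]{K2}), and the use of (\ref{mult}) to descend from a cover is his idea. Takayama \cite{T} studied nonvanishing for the topological fundamental group. We need Lemma \ref{perturb} because the pairs of the next section may be arbitrarily singular away from the generic point of $Z$.
\end{rema}

\section{When is the base locus small?}

We begin with fixed components, for which one application of Theorem \ref{center} to an lc center is enough. Note that if $\hpi(X)$ is large, $X$ contains no rational curve, so $K_X$ is nef by Mori's theorem.

\begin{theo}\label{fixed}
Let $X$ be a smooth projective variety.
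\begin{itemize}
\item[1)] If $X$ is of general type and $m\geq4$, every prime divisor contained in $\Bs|mK_X|$ is contained in $\Sigma(X)$.
\item[2)] If $\hpi(X)$ is large and $L_1$, $L_2$ are ample line bundles, $|2K_X+L_1+L_2|$ is nonempty and has no fixed component.
\end{itemize}
\end{theo}

\begin{proof}
1) Let $S\not\subset\Sigma(X)$ be a prime divisor in $\Bs|mK_X|$. By (\ref{bplus}), $S\not\subset\Bp(K_X)$. Theorem \ref{center} with $Z=X$ and $D=0$ shows that $|2K_X|$ and $|3K_X|$ are nonempty. Multiplying their sections, we see that $S$ is a fixed component of $|jK_X|$ for some $j\in\{2,3\}$, and that we can take $j=2$ when $m=4$. In all cases $j<m-1$.

Take $G\in|jK_X|$ and let $e\geq1$ be the multiplicity of $S$ in $G$. Then $S$ is an lc center of $D=\frac1eG$, and
$$mK_X-K_X-D\equiv\Big(m-1-\frac je\Big)K_X$$
is a positive multiple of $K_X$. Theorem \ref{center} gives $S\not\subset\Bs|mK_X|$, a contradiction.

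2) Both systems $|K_X+L_i|$ are nonempty by Theorem \ref{center}. A fixed component $S$ of their sum is therefore fixed in one of them, say $|K_X+L_1|$. Take $G$ in that system and define $e$ and $D$ as above. The divisor
$$(2K_X+L_1+L_2)-K_X-D\equiv L_2+\Big(1-\frac1e\Big)(K_X+L_1)$$
is ample, and we reach the same contradiction.
\end{proof}

In higher codimension, a divisor through a base component $W$ may only produce an lc center strictly bigger than $W$. We then cut this center with a section of higher degree, in the manner of Kawamata and Shokurov and of Koll\'ar's effective base-point-freeness theorem \cite{K1}. Theorem \ref{center} supplies the section, and the whole process is governed by the codimension of $W$.

\begin{prop}\label{ladder}
Let $M$ be a line bundle on a smooth projective variety $X$ and let $W\subsetneq X$ be a subvariety of codimension at most $c$. Assume that $W\not\subset\Sigma(X)$ and that $W\not\subset\Bp(\lambda M-K_X)$ for every rational number $\lambda>1$. Then
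$$W\not\subset\Bs|mM|\qquad\text{for all } m\geq2^{c+2}.$$
\end{prop}

\begin{proof}
We will use Theorem \ref{center} in the following form.
\begin{itemize}
\item[$(*)$] Let $D\equiv sM$ be effective, and let $Z$ be either $X$ or an lc center of $D$ containing $W$. Then $Z\not\subset\Bs|jM|$ for every integer $j>s+1$.
\end{itemize}
Suppose that $W\subset\Bs|mM|$ for some $m\geq2^{c+2}$. The set
$$\Lambda=\{j\geq1\mid W\not\subset\Bs|jM|\}$$
is closed under addition and does not contain $m$. Let $a$ be its smallest element, with $a=\infty$ if $\Lambda$ is empty.

\medskip\noindent{\em Choice of the degrees.} To each rational number $s$ with $0\leq s\leq m-2$ we attach an integer $j(s)\notin\Lambda$ with $j(s)>s+1$.

If $\lfloor s\rfloor+2<a$, we take $j(s)=\lfloor s\rfloor+2$, so that
\begin{equation}\label{j1}
j(s)\leq s+2.
\end{equation}
Otherwise, we let $j(s)$ be the smallest integer which is at least $\lfloor s\rfloor+2$ and congruent to $m$ modulo $a$. Then $m-j(s)$ is a nonnegative multiple of $a$, so $j(s)\notin\Lambda$. In this case
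\begin{equation}\label{j2}
j(s)\leq s+1+a.
\end{equation}

\medskip\noindent{\em Construction of the centers.} We construct effective $\Q$-divisors $D_i\equiv s_iM$ which are lc at the generic point $w$ of $W$, starting from $D_0=0$, $s_0=0$ and $Z_0=X$. For $i\geq1$, we let $Z_i$ be the smallest lc center of $D_i$ containing $W$.

Assume that $Z_i\neq W$ and $s_i\leq m-2$. By $(*)$, there is a divisor $G\in|j(s_i)M|$ which does not contain $Z_i$. It contains $W$, because $j(s_i)\notin\Lambda$. Let $t_i$ be the lc threshold of $G$ with respect to $(X,D_i)$ at $w$. It is a rational number, and it is positive because $G$ contains no lc center of $D_i$ through $w$. Set
$$D_{i+1}=D_i+t_iG,\qquad s_{i+1}=s_i+t_i\,j(s_i).$$
Some lc center of $D_{i+1}$ through $w$ lies in $G$. If $i\geq1$, then $Z_i$ is also an lc center of $D_{i+1}$. In all cases
$$W\subset Z_{i+1}\subset Z_i\cap G\subsetneq Z_i.$$

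\medskip\noindent{\em Estimate of the degrees.} Suppose that $r\geq1$ steps have been carried out. The centers decrease strictly, so $r\leq c$. Since $D_r$ is lc at $w$, we also have
$$t_0+\dots+t_{r-1}\leq\mult_WD_r\leq c.$$
The inequality of arithmetic and geometric means gives
\begin{equation}\label{product}
\prod_{i<r}(1+t_i)\leq\Big(1+\frac cr\Big)^r\leq2^c.
\end{equation}

Set $u_i=s_i+2$ if $\lfloor s_i\rfloor+2<a$, and $u_i=s_i+1+a$ otherwise. In both cases
$$s_i+2\leq u_i\leq2(s_i+2).$$
If the same formula is used for $i$ and $i+1$, then $u_{i+1}\leq(1+t_i)u_i$ by (\ref{j1}) or (\ref{j2}). As the $s_i$ increase, the formula changes at most once, from the first to the second, and at that step $u_{i+1}\leq2(1+t_i)u_i$.

If the first formula is used for $i=0$, we have $u_0=2$. Otherwise $u_0\leq4$ and no change occurs. With (\ref{product}), we obtain in both cases
$$s_r+2\leq u_r\leq4\prod_{i<r}(1+t_i)\leq2^{c+2}\leq m.$$

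The condition $s_i\leq m-2$ is therefore always satisfied, and the construction continues until $Z_r=W$. At that point $W$ is an lc center of $D_r$ and $m>s_r+1$. By $(*)$, $W\not\subset\Bs|mM|$, which contradicts our assumption.
\end{proof}

\begin{theo}\label{main}
Let $X$ be a smooth projective variety, and let $c\geq1$ and $m\geq2^{c+2}$ be integers.
\begin{itemize}
\item[1)] If $X$ is of general type, every irreducible component of $\Bs|mK_X|$ of codimension at most $c$ is contained in $\Sigma(X)$.
\item[2)] If $\hpi(X)$ is large and $L$ is an ample line bundle, $\Bs|m(K_X+L)|$ has codimension greater than $c$.
\end{itemize}
\end{theo}

\begin{proof}
If $\Sigma(X)\neq X$, the linear systems are nonempty by Theorem \ref{center}, so only proper subvarieties have to be considered. For 1), apply Proposition \ref{ladder} to $M=K_X$ and use (\ref{bplus}). For 2), apply it to $M=K_X+L$. Here $\lambda M-K_X=(\lambda-1)K_X+\lambda L$ is ample for $\lambda>1$, since $K_X$ is nef.
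\end{proof}

\begin{coro}
Let $\Omega$ be a bounded symmetric domain and let $\Gamma\subset\operatorname{Aut}(\Omega)$ be a torsion-free cocompact lattice. Let $B_m\subset\Omega$ be the set of common zeros of the automorphic forms of weight $m$, that is, of the $\Gamma$-invariant holomorphic sections of $mK_\Omega$. Then $\codim B_m\geq2$ for $m\geq4$, and $\codim B_m>c$ for $m\geq2^{c+2}$.
\end{coro}

\begin{proof}
The quotient $X=\Gamma\backslash\Omega$ has ample canonical bundle. Since $\Omega$ contains no compact subvariety of positive dimension, $\pi_1(V^\nu)\to\Gamma$ has infinite image for every positive-dimensional $V\subset X$. The group $\Gamma$ is finitely generated and linear, hence residually finite. So $\hpi(X)$ is large, and Theorems \ref{fixed} and \ref{main} apply.
\end{proof}

We finish with the singularities of a general pluricanonical divisor. Once Theorem \ref{center} is available, the argument is the one used by Koll\'ar for theta divisors (\cite[17.13]{K2}) and by Ambro on Fano varieties (\cite{A}).

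\begin{coro}\label{lct}
Let $X$ be a smooth projective variety of general type with $\hpi(X)$ generically large, and let $G$ be a general member of $|mK_X|$, with $m\geq2$. The pair
$$\Big(X,\frac{m-1}{m}\,G\Big)$$
is log canonical at every point outside $\Sigma(X)$. If $\hpi(X)$ is large and $m\geq16$, the divisor $G$ is normal.
\end{coro}

\begin{proof}
Suppose that the lc threshold $t$ of $G$ at a point $x\notin\Sigma(X)$ is smaller than $\frac{m-1}{m}$. Let $Z$ be an lc center of $tG$ through $x$. By Bertini's theorem, $G$ is smooth outside $\Bs|mK_X|$. Since $t<1$, we get $Z\subset\Bs|mK_X|$. But $mK_X-K_X-tG$ is numerically a positive multiple of $K_X$. In view of (\ref{bplus}), this contradicts Theorem \ref{center}.

For the last assertion, Theorem \ref{main} with $c=2$ shows that the singular locus of $G$ has codimension at least $3$ in $X$. Thus $G$ is normal by Serre's criterion.
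\end{proof}

\begin{thebibliography}{BBP}

\bibitem[A]{A} F.~Ambro, Ladders on Fano varieties, {\em J. Math. Sci.} {\bf 94} (1999), 1126--1135.

\bibitem[AS]{AS} U.~Angehrn and Y.-T.~Siu, Effective freeness and point separation for adjoint bundles, {\em Invent. Math.} {\bf 122} (1995), 291--308.

\bibitem[BBP]{BBP} S.~Boucksom, A.~Broustet and G.~Pacienza, Uniruledness of stable base loci of adjoint linear systems via Mori theory, {\em Math. Z.} {\bf 275} (2013), 499--507.

\bibitem[CH]{CH} J.~A.~Chen and C.~D.~Hacon, Linear series of irregular varieties, in {\em Algebraic geometry in East Asia (Kyoto, 2001)}, World Scientific, 2002, 143--153.

\bibitem[H]{H} J.~Han, A linear bound for Fujita's freeness conjecture, arXiv:2609.01574.

\bibitem[JLT]{JLT} Z.~Jiang, M.~Lahoz and S.~Tirabassi, On the Iitaka fibration of varieties of maximal Albanese dimension, {\em Int. Math. Res. Not.} (2013), 2984--3005.

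\bibitem[Ka]{Ka} Y.~Kawamata, On Fujita's freeness conjecture for 3-folds and 4-folds, {\em Math. Ann.} {\bf 308} (1997), 491--505.

\bibitem[K1]{K1} J.~Koll\'ar, Effective base point freeness, {\em Math. Ann.} {\bf 296} (1993), 595--605.

\bibitem[K2]{K2} J.~Koll\'ar, {\em Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[K3]{K3} J.~Koll\'ar, Singularities of pairs, in {\em Algebraic geometry (Santa Cruz, 1995)}, Proc. Sympos. Pure Math. {\bf 62}, Part 1, 1997, 221--287.

\bibitem[L]{L} R.~Lazarsfeld, {\em Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[O]{O} OpenAI, Fujita's freeness conjecture, preprint, September 23, 2026.

\bibitem[PP]{PP} G.~Pareschi and M.~Popa, Regularity on abelian varieties I, {\em J. Amer. Math. Soc.} {\bf 16} (2003), 285--302.

\bibitem[T]{T} S.~Takayama, Nonvanishing theorems on an algebraic variety with large fundamental group, {\em J. Algebraic Geom.} {\bf 10} (2001), 101--109.

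\end{thebibliography}
\end{document}
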